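\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\Hol}{\mathcal O}
\newcommand{\Vir}{\mathbb V}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Lie}{\mathrm{Lie}}

\begin{document}
\title{From Dubrovin-Frobenius Manifolds to Lax Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Lax representation for the flows of every semisimple bihamiltonian structure admitting a dispersionless limit, and hence for the Dubrovin-Zhang hierarchy of every semisimple Dubrovin-Frobenius manifold. It consists of one Schr\"odinger operator for each canonical coordinate, and an explicit recursion computes it from the flat pencil of metrics and the central invariants. Furthermore, we determine when the Lenard flows of a Dubrovin-Zhang hierarchy have a matrix Lax representation which is polynomial in the spectral parameter and ramified at the canonical coordinates. This happens if and only if the vanishing periods form a simply laced root system.
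\end{abstract}
{\small\noindent{\bf Mathematics Subject Classification (2020).} 37K10; 53D45, 37K25, 17B80, 17B22.}

\section{Introduction}

Every semisimple Dubrovin-Frobenius manifold gives rise to an integrable hierarchy, the Dubrovin-Zhang hierarchy \cite{DZ}. This hierarchy has a bihamiltonian structure of topological type, i.e., all its central invariants equal $\frac1{24}$ \cite{LWZ}. In dimension one it is the KdV hierarchy, whose flows are isospectral deformations of a Schr\"odinger operator. In general, it is defined through a genus expansion, and the definition does not supply a linear problem.

Lax operators are known for particular families. Usually one starts from the operator and then finds the manifold. This was done for the Drinfeld-Sokolov hierarchies \cite{DS}, \cite{DLZ2}, the extended Toda hierarchy \cite{CDZ} and the constrained KP hierarchies \cite{LZZ}. In the same direction, Dinar obtained algebraic Dubrovin-Frobenius manifolds from classical $W$-algebras \cite{Din1} and logarithmic ones from the Adler-Gelfand-Dickey brackets \cite{Din2}. For some manifolds, Hirota equations have been derived from the periods (see for example \cite{GM}, \cite{CLPS}). To our knowledge, no Lax representation was available for a general manifold, or even for the quantum cohomology of $\mathbb P^2$, and it was not known which manifolds admit one by finite polynomial matrices.

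In this article we go from the manifold to the operator and address both questions. To describe the results, let $(P_1,P_2)$ be any semisimple bihamiltonian structure with flat pencil of metrics $\Omega_\lambda=\Omega_2-\lambda\Omega_1$, canonical coordinates $u^1,\dots,u^r$ and central invariants $c_1(u^1),\dots,c_r(u^r)$. For $\lambda$ near $u^i$, the metric $\Omega_\lambda$ has a flat coordinate $p_i$ of unit length which vanishes like $\sqrt{u^i-\lambda}$. We call it a vanishing period. There is a unique vector field $Y(\lambda)$, whose components are formal series of positive degree in $u_x,u_{xx},\dots$, with the following properties. Its coefficients are rational in $\lambda$, have poles only at the points $u^j$ and vanish at infinity. Moreover, for each $i$, the series
\[
U_i=\frac12J_i^2+12c_i(\lambda)\Big(\frac{J_{i,xx}}{J_i}-\frac32\frac{J_{i,x}^2}{J_i^2}\Big),\qquad J_i=p_i+Y(p_i),
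\]
has no pole at $\lambda=u^i$, and neither has $Y(v)$ for the flat coordinates $v$ orthogonal to $p_i$. Our first result is that, after a Miura transformation, every bihamiltonian flow is equivalent to the compatibility conditions of the linear problems
\[
\big(24c_i(\lambda)\partial_x^2+U_i\big)\psi_i=0,\qquad
\psi_{i,t}=B_i\psi_{i,x}-\tfrac12B_{i,x}\psi_i,\qquad i=1,\dots,r.
\]
Here the spectral parameter of the $i$-th problem runs over a disc containing $u^i$. The series $U_i$, $B_i$ and all dispersive terms of the flow are computed by taking polar parts in $\lambda$ (see Theorem \ref{lax}).

The reason behind this result is a normal form. Near $\lambda=u^i$, the bracket $P_2-\lambda P_1$ is the direct sum of a constant bracket and the Adler-Gelfand-Dickey bracket of order two with central term $12c_i(\lambda)\partial_x^3$ (see Theorem \ref{normal}). We obtain it by gluing these local models. As a by-product, we get a short constructive proof of the theorem of Carlet, Posthuma and Shadrin \cite{CPS} that arbitrary central invariants occur.

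Our second result decides when the $r$ linear problems can be replaced by a single one, given by finite matrices polynomial in $\lambda$. For the Lenard flows of a Dubrovin-Zhang hierarchy, this is possible if and only if the analytic continuations of $p_1,\dots,p_r$ form a simply laced root system. In that case the matrices can be taken in the corresponding semisimple Lie algebra (see Theorem \ref{roots} and Corollary \ref{ade}). If the Stokes matrix $S$ satisfies $\det(S+S^T)\ne0$, then the Lenard flows span the hierarchy, and the condition says that $S+S^T$ is a positive definite integer matrix. Thus there is no such representation for $\mathbb P^2$, nor for the orbit spaces of the Coxeter groups which are not simply laced.

Several ideas have their origin elsewhere. Attaching one copy of KdV to each canonical coordinate underlies Givental's formula \cite{Giv}. Schr\"odinger operators whose potentials depend on the spectral parameter were studied in \cite{AF}. The gluing in Section \ref{suff} is a formal version of the use of Airy parametrices in Riemann-Hilbert problems \cite{DKMVZ}. Dispersion relations were used as Miura invariants in \cite{AL}. We also rely on the theorem of Dubrovin, Liu and Zhang that central invariants determine a bihamiltonian structure.

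The plan is the following. Sections 2 and 3 recall what we need on bihamiltonian structures and Dubrovin-Frobenius manifolds. Section 4 introduces the vanishing periods, and Section 5 treats the local model. In Section 6 we prove the normal form, and in Section 7 we construct the Lax operators. Section 8 contains the relation to root systems. The last section discusses the scope of the results.

We work over $\C$, locally on the manifold. All series in the derivatives of $u$ are formal.

\section{Semisimple bihamiltonian structures}

Let $M=D_1\times\dots\times D_r$, where $D_i\subset\C$ are small disjoint discs with coordinates $u^i$, and put $\partial_j=\partial/\partial u^j$. A differential polynomial is a polynomial in $\partial_x^su^j$, $s\ge1$, with coefficients holomorphic on $M$. We assign degree $s$ to $\partial_x^su^j$. Let $\A$ be the ring of formal sums $F=\sum_{d\ge0}F_d$, where $F_d$ is a differential polynomial of degree $d$. We say that $F$ has positive degree if $F_0=0$.

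A flow is a system $u^j_t=X^j$, where $X^j\in\A$ have positive degree. A Miura transformation is a map $\Phi:u^j\mapsto u^j+F^j$, where $F^j$ have positive degree. The substitution $H\circ\Phi$ is defined by Taylor expansion. These transformations form a group, and they act on local Poisson brackets by pull-back.

We consider compatible local Poisson brackets $\{u^i(x),u^j(y)\}_a=P_a^{ij}\delta(x-y)$, $a=1,2$, admitting a dispersionless limit. Grouping terms by degree, with $\deg\partial_x=1$, we write
\[
P_a^{ij}=\Big(\Omega_a^{ij}\partial_x+\sum_l\Gamma^{ij}_{a,l}u^l_x\Big)+\big(R_a^{ij}\partial_x^2+\dots\big)+\big(Q_a^{ij}\partial_x^3+\dots\big)+\cdots .
\]
The first group is denoted by $P_a^{[0]}$. We assume that the structure is semisimple and that $u^i$ are its canonical coordinates, i.e.,
\[
\Omega_1^{ij}=f^i\delta^{ij},\qquad \Omega_2^{ij}=u^if^i\delta^{ij},
\]
where the functions $f^i$ do not vanish. We put $P_\lambda=P_2-\lambda P_1$ and $\Omega_\lambda=\Omega_2-\lambda\Omega_1$. Where $\lambda\ne u^1,\dots,u^r$, the metric $\Omega_\lambda$ is flat, and in its flat coordinates $P_\lambda^{[0]}$ is a constant matrix times $\partial_x$. The central invariants are
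\begin{equation}\label{ci}
c_i=\frac1{3(f^i)^2}\Big(Q_2^{ii}-u^iQ_1^{ii}+\sum_{j\ne i}\frac{(R_2^{ji}-u^iR_1^{ji})^2}{f^j(u^j-u^i)}\Big).
\end{equation}

\begin{theorem}[\cite{LZ}, \cite{DLZ1}]\label{dlz}
The function $c_i$ depends only on $u^i$. Two semisimple bihamiltonian structures with the same dispersionless limit are related by a Miura transformation if and only if their central invariants coincide.
\end{theorem}

A flow is called bihamiltonian if it preserves $P_1$ and $P_2$. Examples are the Lenard flows $u_t=P_1\delta H_m$, where $\delta$ is the variational derivative and the local functionals $H_m$ satisfy
\begin{equation}\label{lenard}
P_1\delta H_0=0,\qquad P_1\delta H_{m+1}=P_2\delta H_m,\quad m\ge0.
\end{equation}
We will use two elementary facts.

\begin{lemma}\label{prim}
Let $F=\partial_xH$, where $H$ is homogeneous of positive degree. Then the coefficients of $H$ are universal constant linear combinations of the coefficients of $F$ and their partial derivatives.
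\end{lemma}
\begin{proof}
Write $\partial_x=\partial'+\sum u^j_x\partial_j$, where $\partial'$ acts only on the derivatives of $u$. The operator $\partial'$ is injective on polynomials without constant term. Let $H^{(m)}$ be the part of $H$ consisting of monomials with $m$ factors. Then $H^{(0)}=0$ and $\partial'H^{(m)}=F^{(m)}-\sum u^j_x\partial_jH^{(m-1)}$. Apply a left inverse of $\partial'$ and use induction on $m$.
\end{proof}

\begin{lemma}\label{cas}
Where $\Omega_\lambda$ is nondegenerate, two densities of Casimirs of $P_\lambda$ with the same term of degree zero differ locally by a total derivative. Moreover, the Casimirs are conserved by every bihamiltonian flow.
\end{lemma}
\begin{proof}
Let $F$ be a Casimir density of positive degree. In flat coordinates of $\Omega_\lambda$, the lowest term of $\delta\int F$ is annihilated by $\partial_x$ and has positive degree. Hence $\delta\int F=0$, and $F$ is locally a total derivative. This applies to the difference of the two densities, and also to the derivative of a Casimir density along a flow preserving $P_\lambda$.
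\end{proof}

\section{Dubrovin-Frobenius manifolds}\label{DF}

We refer to \cite{Du1}, \cite{Du2} for the definitions. Let $M$ be a neighborhood of a semisimple point of a Dubrovin-Frobenius manifold at which the canonical coordinates are distinct. The flat metric $\Omega_1$ and the intersection form $\Omega_2$ define a semisimple pair $(P_1^{[0]},P_2^{[0]})$. The identity vector field $e=\sum\partial_j$ is parallel for $\Omega_1$, and $\Lie_e\Omega_2=\Omega_1$.

\begin{theorem}[\cite{LWZ}]\label{lwz}
The flows of the Dubrovin-Zhang hierarchy of $M$ are bihamiltonian flows of a bihamiltonian structure with dispersionless limit $(P_1^{[0]},P_2^{[0]})$ and central invariants $c_i=\frac1{24}$.
\end{theorem}

The recursion relations of the hierarchy \cite{DZ} show that the Lenard flows lie in the span of the Dubrovin-Zhang flows. The two spans are equal if the grading operator of $M$ has no eigenvalue in $\frac12+\mathbb Z$. In terms of the Stokes matrix $S$, this condition reads $\det(S+S^T)\neq0$ \cite{Du2}.

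Until Section \ref{secroots}, we work with an arbitrary semisimple bihamiltonian structure.

\section{Vanishing periods}

In this section, we study the metric $\Omega_\lambda$ near the hypersurface $\Sigma_i=\{\lambda=u^i\}\subset M\times D_i$, where it degenerates. The symbol $d$ denotes the differential with respect to $u$.

\begin{lemma}\label{turn}
If the discs are small enough, there are holomorphic functions $T_i,v_i^1,\dots,v_i^{r-1}$ on $M\times D_i$ which are coordinates on $M$ for each $\lambda\in D_i$ and satisfy
\[
\Omega_\lambda(dT_i,dT_i)=2T_i,\qquad \Omega_\lambda(dT_i,dv_i^a)=0,\qquad\Omega_\lambda(dv_i^a,dv_i^b)=\delta^{ab}.
\]
The quotient $T_i/(u^i-\lambda)$ is holomorphic, does not vanish, and equals $2/f^i$ on $\Sigma_i$.
\end{lemma}
\begin{proof}
After the substitution $u^i=\lambda+s^2$, the covariant metric becomes
\[
\frac{4\,ds^2}{f^i}+\sum_{j\ne i}\frac{(du^j)^2}{(u^j-\lambda)f^j}.
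\]
It is holomorphic and nondegenerate near $s=0$, it is flat by continuity, and $s\mapsto-s$ is an isometry. Take the normal coordinates $p_i,v_i^1,\dots,v_i^{r-1}$ defined by the normalized coordinate frame at a fixed point of $s=0$. They are orthonormal flat coordinates, holomorphic in $\lambda$. The function $p_i$ is odd in $s$ and the others are even. Hence $T_i=\frac12p_i^2$ and $v_i^a$ are holomorphic functions of $(u,\lambda)$ with nonzero Jacobian in $u$. Finally, $(\partial_sp_i)^2=4/f^i$ on $s=0$.
\end{proof}

We call $p_i=\sqrt{2T_i}$ the $i$-th vanishing period. Up to sign, it is the only odd flat coordinate of unit length.

We need three versions of $\A$ in which the coefficients depend on $\lambda$:
\begin{itemize}
\item in $\Hol_i$, they are holomorphic on $M\times D_i$;
\item in $\M_i$, they are meromorphic on $M\times D_i$ with poles only on $\Sigma_i$;
\item in $\R$, they are meromorphic on $M\times\mathbb P^1$ with poles only on $\Sigma_1,\dots,\Sigma_r$.
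\end{itemize}
The order of the poles may grow with the degree. These rings are closed under $\partial_j$ and $\partial_x$, and each has its group of Miura transformations. A vector field over one of them is an expression $Z=\sum Z^j\partial_j$ with $Z^j$ in that ring, and $Z(\pi)=\sum Z^j\partial_j\pi$ for a function $\pi(u,\lambda)$. We write $[F]_i$ for the polar part of the Laurent expansion of $F\in\M_i$ in $\lambda-u^i$. It belongs to $\R$ and vanishes at $\lambda=\infty$. Polar parts of vector fields are taken componentwise.

\begin{lemma}\label{ML}
Let $Z_i$ be a vector field over $\M_i$, $i=1,\dots,r$.
\begin{enumerate}
\item There is a unique $Z$ over $\R$ such that $Z|_{\lambda=\infty}=0$ and each $Z-Z_i$ is over $\Hol_i$.
\item There is a unique $Z$ over $\R$ such that each $Z-Z_i$ is over $\Hol_i$ and $(Z-Z_i)(T_i)\in T_i\Hol_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Liouville's theorem, all $Z-Z_i$ are holomorphic exactly when $Z=Z_\infty+\sum_i[Z_i]_i$, with $Z_\infty$ independent of $\lambda$. On $\Sigma_i$ we have $dT_i=2du^i/f^i$. Thus the last condition in (2) says that the $i$-th component of $Z-Z_i$ vanishes at $\lambda=u^i$. This determines $Z_\infty^i$.
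\end{proof}

From now on, $\pi$ denotes an arbitrary local flat coordinate of $\Omega_\lambda$. It satisfies
\begin{equation}\label{flat}
\partial_j\partial_m\pi=\sum_l\Gamma^l_{jm}\partial_l\pi .
\end{equation}
The Christoffel symbols $\Gamma_{jm}^l$ of $\Omega_\lambda$ belong to $\R$, have at most simple poles, and become those of $\Omega_1$ at $\lambda=\infty$. By \eqref{flat}, the expressions $Z(\pi)$ with $Z$ over $\R$ are closed under $\partial_j$, $\partial_x$ and differentiation along flows. For the same reason, the formula
\begin{equation}\label{PhiY}
\pi\circ\Phi=\pi+Y(\pi)\quad\text{for all }\pi
\end{equation}
defines a bijection between Miura transformations $\Phi$ over $\R$ and vector fields $Y$ of positive degree over $\R$. Indeed, if $\Phi(u)=u+F$, then Taylor's formula gives $Y=F$ up to terms at least quadratic in $F$. At $\lambda=\infty$, the map $\Phi$ is the identity if and only if $Y$ vanishes.

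\section{Adler-Gelfand-Dickey bracket of order two}

The second Adler-Gelfand-Dickey bracket on the operators $2\kappa\partial_x^2+T$ is given, up to a factor, by
\[
\Vir_\kappa=2T\partial_x+T_x+\kappa\partial_x^3 .
\]
By Lemma \ref{turn}, in the coordinates $(T_i,v_i)$ we have $P^{[0]}_\lambda=\Vir_0\oplus\partial_x\oplus\dots\oplus\partial_x$. In this section, we introduce two Miura transformations relating $\Vir_0$ to $\Vir_\kappa$. Both have poles at $T=0$.

Put $\Sch(J)=J_{xx}/J-\frac32(J_x/J)^2$. The first transformation is
\[
W_\kappa:\ T\mapsto T+\kappa\,\Sch(\sqrt{2T})=T+\kappa\Big(\frac{T_{xx}}{2T}-\frac{5T_x^2}{8T^2}\Big).
\]
Then $\mathcal J_\kappa(T)=\sqrt{2T}\circ W_\kappa^{-1}$ is the solution $J$ with leading term $\sqrt{2T}$ of the equation
\begin{equation}\label{wkb}
T=\tfrac12J^2+\kappa\,\Sch(J).
\end{equation}
If $T$ and $J$ are related by \eqref{wkb}, then for any $B$
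\begin{equation}\label{cocycle}
J_t=(BJ)_x\quad\Longleftrightarrow\quad T_t=\Vir_\kappa B .
\end{equation}
To check this, put $y=J_x/J$. Then $\Sch(J)=y_x-\frac12y^2$ and $y_t=(B_x+By)_x$, which gives $\Sch(J)_t=2\Sch(J)B_x+\Sch(J)_xB+B_{xxx}$. The converse holds because $W_\kappa$ is invertible. In particular, $\int\mathcal J_\kappa(T)\,dx$ is a Casimir of $\Vir_\kappa$.

The second transformation is Poisson. The classical Miura map is not suitable for our purpose, because it is two-valued around $T=0$.

\begin{proposition}\label{darboux}
There is a Miura transformation $G_\kappa$, with terms of even degree and coefficients in $\C[\kappa,T,T^{-1}]$, such that $G_\kappa^*\Vir_\kappa=\Vir_0$.
\end{proposition}
\begin{proof}
We use Moser's argument \cite{Mos}. Put $\kappa=-\sigma^2$. The Miura map $T=\frac12q^2+\sigma q_x$ sends the bracket $\partial_x$ to
$(q+\sigma\partial_x)\partial_x(q-\sigma\partial_x)=\Vir_\kappa$.
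By \eqref{wkb}, its two local inverses are $q_\pm=\pm J-\sigma J_x/J$, where $J=\mathcal J_\kappa(T)$. Differentiating with respect to $\sigma$, we see that both vector fields $\xi=\partial_xq_\pm$ satisfy
\[
\partial_\sigma\Vir_{-\sigma^2}+\Lie_\xi\Vir_{-\sigma^2}=0 .
\]
Hence so does their mean $-\sigma\,\partial_x^2\log J$, and its flow carries $\Vir_0$ to $\Vir_\kappa$. In terms of $\kappa$, this flow is
\[
\partial_\kappa G_\kappa=\tfrac12\,\partial_x^2\log\mathcal J_\kappa(G_\kappa),\qquad G_0=T.
\]
It is solved degree by degree. The solution has the stated form, since $\partial_x^2\log\mathcal J_\kappa(T)$ has terms of positive even degree with coefficients in $\C[\kappa,T,T^{-1}]$.
\end{proof}

\section{A bihamiltonian structure by gluing}

We fix the notation $\kappa_i=12c_i(\lambda)$, $\lambda\in D_i$. Let $G_i$ and $W_i$ be the Miura transformations over $\M_i$ which fix all $v_i^a$ and act on $T_i$ by $G_{\kappa_i}$ and $W_{\kappa_i}$, respectively.

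\begin{lemma}\label{birk}
There is a unique Miura transformation $\Phi$ over $\R$, equal to the identity at $\lambda=\infty$, such that each $\Phi_i=G_i\circ\Phi$ is over $\Hol_i$. The maps $\Phi$ and $\Phi_i$ have only terms of even degree.
\end{lemma}
\begin{proof}
The term of degree $d$ in $G_i\circ\Phi$ is the sum of the term of degree $d$ in $\Phi$ and an expression over $\M_i$ in the lower terms of $\Phi$. Apply Lemma \ref{ML}(1) inductively. For odd $d$ that expression is zero.
\end{proof}

\begin{theorem}\label{normal}
Let $(P^{[0]}_1,P^{[0]}_2)$ be semisimple and let $c_i$ be any holomorphic functions on $D_i$. Then $\Phi^*P^{[0]}_\lambda$ has the form $P_2-\lambda P_1$, where $(P_1,P_2)$ is a bihamiltonian structure with central invariants $c_i$.

Consequently, for every semisimple bihamiltonian structure and every $i$, there is a Miura transformation over $\Hol_i$ which brings $P_\lambda$, in the coordinates $(T_i,v_i)$, to the form
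\begin{equation}\label{nf}
\Vir_{12c_i(\lambda)}\oplus\partial_x\oplus\dots\oplus\partial_x .
\end{equation}
\end{theorem}
\begin{proof}
The operator $P_\lambda=\Phi^*P^{[0]}_\lambda$ is Poisson, and its coefficients lie in $\R+\lambda\R$. By Proposition \ref{darboux}, for $\lambda\in D_i$ it is the pull-back of \eqref{nf} by $\Phi_i$. Hence it has no pole on $\Sigma_i$. By Liouville's theorem it is linear in $\lambda$.

To find the central invariants, we evaluate $P_\lambda$ at a constant loop and replace $\partial_x$ by a variable $k$. We get
\[
\ell(k)\,\mathrm{diag}\big(2T_ik+\kappa_ik^3,\ k,\dots,k\big)\,\ell(k)^T,
\]
where the matrix $\ell(k)$ is even in $k$ and $\ell(0)=\partial u/\partial(T_i,v_i)$. Thus $R_1=R_2=0$. At $\lambda=u^i$, we have $T_i=0$ and the $i$-th row of $\ell(0)$ is $(f^i/2,0,\dots,0)$. So the $(i,i)$ entry equals $\frac14(f^i)^2\kappa_ik^3+O(k^5)$. Formula \eqref{ci} gives the value $\kappa_i/12=c_i$. The last statement follows from Theorem \ref{dlz}.
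\end{proof}

\section{Lax operators}

In this section, we replace the infinite series $G_i$ by the finite expressions $W_i$. This leads to closed equations for the Lax operators. For a vector field $Y$ of positive degree over $\R$, we put
\begin{equation}\label{JU}
J[\pi]=\pi+Y(\pi),\qquad J_i=J[p_i],\qquad U_i=\tfrac12J_i^2+\kappa_i\,\Sch(J_i)\in\M_i .
\end{equation}

\begin{proposition}\label{Y}
There is a unique $Y$ vanishing at $\lambda=\infty$ such that $U_i$ and $J[v_i^a]$ belong to $\Hol_i$ for all $i$ and $a$. It is determined by the recursion
\begin{equation}\label{rec}
Y=-\sum_{i=1}^r\Big[\Big(\tfrac12Y(p_i)^2+\kappa_i\,\Sch\big(p_i+Y(p_i)\big)\Big)\frac{\partial}{\partial T_i}\Big]_i ,
\end{equation}
where $\partial/\partial T_i$ refers to the coordinates $(T_i,v_i)$.
\end{proposition}
\begin{proof}
Let $N_i$ be the coefficient of $\partial/\partial T_i$ in \eqref{rec}. Then $U_i=T_i+Y(T_i)+N_i$. So the conditions say that $Y+N_i\,\partial/\partial T_i$ is over $\Hol_i$ for all $i$. By Lemma \ref{ML}(1), this is equivalent to \eqref{rec}. The term of degree $d$ in $N_i$ involves only terms of $Y$ of degree less than $d$.
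\end{proof}

We fix this $Y$. It depends only on the flat pencil of metrics and on the central invariants.

\begin{proposition}\label{casimirs}
After a Miura transformation independent of $\lambda$, the functionals $\int J[\pi]\,dx$ are Casimirs of $P_\lambda$.
\end{proposition}
\begin{proof}
By Theorem \ref{dlz}, we can assume that $P_\lambda$ is the pencil constructed in Theorem \ref{normal}. Call a collection of Miura transformations $\Phi$ over $\R$ and $\Phi_i$ over $\Hol_i$ admissible if
\begin{equation}\label{two}
\pi\circ\Phi\qquad\text{and}\qquad\pi\circ W_i^{-1}\circ\Phi_i
\end{equation}
are Casimir densities of $P_\lambda$ for all $\pi$ and $i$. The collection in Lemma \ref{birk} is admissible, because $\mathcal J_{\kappa_i}(T_i)$ and $v_i^a$ are Casimir densities of \eqref{nf}. For this collection, the densities \eqref{two} agree in degrees less than $2$.

Suppose that they agree in degrees less than $d\geq2$. By Lemma \ref{cas}, the second minus the first is locally a total derivative. Apply Lemma \ref{prim} to its term of degree $d$. The primitive lies in $p_i\M_i$ for $\pi=p_i$, and in $\M_i$ for $\pi=v_i^a$. Hence this term equals $\partial_xZ_i(\pi)$ for a vector field $Z_i$ of degree $d-1$ over $\M_i$. Take $Z$ from Lemma \ref{ML}(2), and write $(Z-Z_i)(T_i)=2T_i\beta_i$ with $\beta_i\in\Hol_i$.

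Using \eqref{PhiY}, we change $\Phi$ so that $\pi\circ\Phi$ increases by $\partial_xZ(\pi)$. We replace $\Phi_i$ by $E_i\circ\Phi_i$, where $E_i$ is the time-one map of the flow
\[
\dot T_i=\Vir_{\kappa_i}\beta_i,\qquad \dot v_i^a=\partial_x\big((Z-Z_i)(v_i^a)\big).
\]
The map $E_i$ is over $\Hol_i$. By \eqref{cocycle}, it changes $\pi\circ W_i^{-1}$ by a total derivative. The term of degree $d$ of this change is $\partial_x\big((Z-Z_i)(\pi)\big)$, since $\beta_ip_i=(Z-Z_i)(p_i)$. Thus the new collection is admissible, the lower terms are unchanged, and the densities \eqref{two} now agree in degree $d$.

In the limit, we obtain an admissible collection with $W_i\circ\Phi=\Phi_i$. Take $\Phi|_{\lambda=\infty}(u)$ as new dependent variables. Then $\Phi$ is the identity at infinity, and $W_i\circ\Phi$ is still over $\Hol_i$. Under \eqref{PhiY}, these are the conditions of Proposition \ref{Y}. Hence $\pi\circ\Phi=J[\pi]$.
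\end{proof}

We use these dependent variables from now on. The following is our first main result. By Theorem \ref{lwz}, it applies to every Dubrovin-Zhang hierarchy, for which $L_i=\partial_x^2+U_i$.

\begin{theorem}\label{lax}
Let $(P_1,P_2)$ be a semisimple bihamiltonian structure, and put
\[
L_i=24c_i(\lambda)\,\partial_x^2+U_i,\qquad\lambda\in D_i,
\]
where $U_i$ is given by \eqref{JU} and \eqref{rec}. Every bihamiltonian flow is equivalent to the Lax equations
\begin{equation}\label{laxeq}
\partial_tL_i=\big(B_i\partial_x+\tfrac32B_{i,x}\big)L_i-L_i\big(B_i\partial_x-\tfrac12B_{i,x}\big),\qquad i=1,\dots,r,
\end{equation}
with $B_i\in\Hol_i$. The series $B_i$ and the flow are obtained from the dispersionless limit as follows.
\begin{enumerate}
\item The limit has the form $u_t^j=V^j(u)u^j_x$. The leading term $b_i$ of $B_i$ is the holomorphic function satisfying $\partial_j(b_ip_i)=V^j\partial_jp_i$ for all $j$. It equals $V^i$ on $\Sigma_i$.
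\item The series $B_i$ and a vector field $Z$ of positive degree over $\R$ are determined recursively by
\begin{equation}\label{recB}
Z-B_iY\ \text{is over }\Hol_i,\qquad (Z-B_iY)(T_i)=2T_i(B_i-b_i).
\end{equation}
\item For every flat coordinate $w$ of $\Omega_1$, the flow reads
\[
w_t=\sum_jV^j\partial_jw\,u^j_x+\partial_x\big(Z|_{\lambda=\infty}(w)\big).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{casimirs} and Lemma \ref{cas}, locally $J[\pi]_t=\partial_xK[\pi]$ for some $K[\pi]$. Write the dispersionless limit as $u^j_t=\sum_lV^j_lu^l_x$. Then the form $\sum_{j,l}V^j_l\partial_jp_i\,du^l$ is closed. For $l\ne i$, the coefficient of $(u^i-\lambda)^{-3/2}du^i\wedge du^l$ in its differential shows that $V^i_l=0$. So the limit is diagonal. In the variable $s$ of Lemma \ref{turn}, the form is now holomorphic and odd. Its odd primitive is $b_ip_i$ with $b_i$ holomorphic, and differentiating in $s$ gives $b_i=V^i$ on $\Sigma_i$.

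The part of $J[\pi]_t$ of degree at least $2$ has the form $F(\pi)$ with $F$ over $\R$. By Lemma \ref{prim} and \eqref{flat}, the part of $K[\pi]$ of positive degree equals $Z(\pi)$ for a vector field $Z$ over $\R$. We set
\[
K[p_i]=b_ip_i+Z(p_i),\qquad B_i=K[p_i]/J_i\in\M_i .
\]
Then $J_{i,t}=(B_iJ_i)_x$, and \eqref{cocycle} gives
\begin{equation}\label{Ut}
U_{i,t}=2U_iB_{i,x}+U_{i,x}B_i+\kappa_iB_{i,xxx}.
\end{equation}
This is the expanded form of \eqref{laxeq}.

We claim that $B_i\in\Hol_i$. Otherwise, write the term of lowest degree having a pole as $T_i^{-m}\beta$, where $m\ge1$ and $\beta$ is holomorphic and not divisible by $T_i$. The left hand side of \eqref{Ut} is holomorphic. Hence so is
\[
(2T_i\partial_x+T_{i,x})(T_i^{-m}\beta)=(1-2m)T_{i,x}\beta\,T_i^{-m}+2\beta_xT_i^{1-m}.
\]
This is impossible, since $T_{i,x}=2u^i_x/f^i\neq0$ on $\Sigma_i$.

Equations \eqref{Ut} determine $u_t$. Indeed, if two values of $u_t$ satisfy them, the lowest term $E$ of their difference satisfies $\sum_jE^j\partial_jT_i=0$. Setting $\lambda=u^i$ gives $E^i=0$.

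Multiplying $b_ip_i+Z(p_i)=B_i(p_i+Y(p_i))$ by $p_i$ gives the second relation in \eqref{recB}. Since $J[v_i^a]_t\in\Hol_i$, Lemma \ref{prim} gives $Z(v_i^a)\in\Hol_i$. Also $Y(v_i^a)\in\Hol_i$, and the first relation follows. The term of degree $d$ in $B_iY$ involves only lower terms of $B_i$. So Lemma \ref{ML}(2) determines the term of degree $d$ in $Z$, and then \eqref{recB} determines that of $B_i$. Finally, (3) is the identity $J[\pi]_t=\partial_xK[\pi]$ at $\lambda=\infty$.
\end{proof}

When $\kappa_i\ne0$, the linear problems have the formal solutions
\begin{equation}\label{psi}
\psi_\pm=\theta_x^{-1/2}e^{\pm\theta/2},\qquad \theta_x=J_i/\sqrt{-\kappa_i},\qquad\theta_t=B_i\theta_x .
\end{equation}
Thus their phases give Casimirs of the pencil. Up to constant factors, the two solutions are exchanged when $\lambda$ goes around $u^i$. So the Lax pair cannot be made triangular over $\M_i$, unlike the trivial pairs that one can attach to any conservation law.

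The theorem gives the dispersion relation to all orders. For $F\in\A$, let $F'(k)$ be the row vector with entries $\sum_sk^s\,\partial F/\partial(\partial_x^su^j)$, evaluated at a constant loop. For a bihamiltonian flow $u_t=X$ we have $X'(k)=k\,\mathrm{diag}(V^j)+O(k^2)$. If $V^i\ne V^j$ for all $j\ne i$, this matrix has a formal eigenvector $\rho=\partial_i+O(k)$ with eigenvalue $\omega=V^ik+O(k^2)$. We write $\widehat F=F'(k)\rho$, so that $\widehat F=\partial_iF_0+O(k)$.

\begin{corollary}\label{disp}
The series $\omega$ converges and equals $k\,b_i(u,\Lambda)$, where $\Lambda(u,k)=u^i+3c_if^ik^2+O(k^4)$ is the solution of $T_i(u,\Lambda)+6c_i(\Lambda)k^2=0$.
\end{corollary}
\begin{proof}
Linearizing \eqref{Ut} gives $(\omega-kb_i)\widehat U_i=k(2T_i+\kappa_ik^2)\widehat B_i$. Substitute $\lambda=\Lambda$ and note that $\widehat U_i$ is invertible near $\Sigma_i$.
\end{proof}

\begin{example}
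Let $r=1$, $f^1=1$ and $c_1(\lambda)=a_0+a_1\lambda$. Then $T_1=2(u-\lambda)$, and $U_1$ is rational in $\lambda$ without finite poles. Expanding \eqref{JU} at infinity, we get
\[
L_1=24(a_0+a_1\lambda)\partial_x^2+2(u-3a_1u_{xx}-\lambda).
\]
For $a_0=0$, this is the Camassa-Holm spectral problem. For $a_1=0$ and $V^1=u$, equations \eqref{recB} have the solution $B_1=b_1=(u+2\lambda)/3$, $Z=b_1Y$. The flow is the KdV equation $u_t=uu_x+2a_0u_{xxx}$.
\end{example}

\begin{example}
Consider the logarithmic manifold of \cite{Din2} with potential $\frac12t_1^2t_2+\frac12t_2^2\log t_2$. Then
\[
\Omega_\lambda=\begin{pmatrix}2&t_1-\lambda\\t_1-\lambda&2t_2\end{pmatrix},\qquad T_i=t_2-\tfrac14(t_1-\lambda)^2,\qquad v^1_i=t_1/\sqrt2,\qquad i=1,2.
\]
Take $c_1=c_2=\frac1{24}$. The difference $U_i-T_i$ does not depend on $i$, has no poles and vanishes at infinity. Hence $L_1=L_2=\partial_x^2+t_2-\frac14(t_1-\lambda)^2$, which is the Lax operator of the Kaup-Broer system.
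\end{example}

\section{Relation to root systems}\label{secroots}

In this section, the flat pencil comes from a Dubrovin-Frobenius manifold and the central invariants are nonzero constants.

The metric $\Omega_\lambda$ is invariant under $e+\partial_\lambda$. By uniqueness, so is $p_i$, i.e., $\partial_\lambda p_i=-e(p_i)$. Then \eqref{flat} gives a linear system in $\lambda$ for $dp_i$ with coefficients $-\sum_m\Gamma^l_{jm}$. These have simple poles, and they vanish at infinity because $e$ is parallel for $\Omega_1$. Hence $p_i$ continues analytically along every path in
\[
\mathcal X=\{(u,\lambda)\in M\times\C:\ \lambda\ne u^1,\dots,u^r\},
\]
and each branch and its gradient have at most polynomial growth in sectors at $\lambda=\infty$. The branches are flat coordinates. The products $(\pi,\pi')=\Omega_\lambda(d\pi,d\pi')$ of branches do not depend on $u$, and by invariance they do not depend on $\lambda$.

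Fix a base point in $\mathcal X$ and disjoint paths leading to $\Sigma_1,\dots,\Sigma_r$. They define free generators $\gamma_i$ of $\pi_1(\mathcal X)$ and germs
\[
\alpha_i=p_i/\sqrt{-12c_i}
\]
at the base point. Let $\Delta$ be the set of all analytic continuations of $\alpha_1,\dots,\alpha_r$ along loops. Near $\Sigma_i$, any $\beta\in\Delta$ is the sum of $(\beta,p_i)p_i$ and a linear combination of $1,v_i^1,\dots,v_i^{r-1}$. The coefficients depend only on $\lambda$. They are holomorphic on $D_i$, since one can go around $\Sigma_i$ with $\lambda$ fixed. Thus the monodromy along $\gamma_i$ is the reflection
\begin{equation}\label{PL}
s_i\beta=\beta-\frac{2(\beta,\alpha_i)}{(\alpha_i,\alpha_i)}\,\alpha_i .
\end{equation}
Consequently, $\Delta$ is stable under the reflections in all its elements. It is a root system in its linear span, in the sense of \cite{Bou}, exactly when it is finite and all the numbers $2(\beta,\alpha_i)/(\alpha_i,\alpha_i)$ are integers.

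\begin{definition}\label{poly}
A polynomial Lax representation of a set of flows consists of a square matrix $A$ over $\A[\lambda]$ and, for each flow, a matrix $B$ over $\A[\lambda]$ such that
\begin{equation}\label{zcr}
A_t-B_x+[A,B]=0 .
\end{equation}
We require that, for each $i$, some eigenvalue of the leading term $A_0(u,\lambda)$ is ramified along $\Sigma_i$.
\end{definition}

Here the degree in $\lambda$ of each matrix is bounded uniformly in the differential degree. The last requirement says that the canonical coordinates are branch points of the spectral curve, as they are for the Drinfeld-Sokolov hierarchies. Without it, a diagonal matrix of conserved densities would always be a solution.

\begin{theorem}\label{roots}
Consider a bihamiltonian structure with nonzero constant central invariants whose dispersionless limit comes from a semisimple Dubrovin-Frobenius manifold $M$.
\begin{enumerate}
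\item Suppose $\Delta$ is a reduced root system, and let $\mathfrak g$ be the corresponding semisimple Lie algebra. Then, after shrinking $M$, the Lenard flows have a polynomial Lax representation with values in $\mathfrak g$. Each flow is equivalent to its equation \eqref{zcr}.
\item If the Lenard flows have a polynomial Lax representation, then $\Delta$ is a root system.
\end{enumerate}
\end{theorem}

Both parts use the following description of Lenard flows. By \eqref{lenard},
\[
P_1\delta H_{m+1}=P_\lambda\,\delta\sum_{l=0}^m\lambda^{m-l}H_l .
\]
Let $h_l(u)$ be the leading term of the density of $H_l$, and put $h=\sum_{l=0}^m\lambda^{m-l}h_l$. Then in the proof of Theorem \ref{lax} we can take
\begin{equation}\label{flux}
K[\pi]=\Omega_\lambda(d\pi,dh)+Z(\pi),\qquad b_i=\Omega_\lambda(dp_i,dh)/p_i .
\end{equation}
At a given point of $M$, the covectors $dh_0,\dots,dh_m$ can be prescribed arbitrarily. Indeed, take a flat coordinate $\pi$, holomorphic near $\lambda=\infty$, with $d\pi=\sum_{l=0}^m\lambda^{-l}dh_l$ at that point. The coefficients of the Casimir $\int J[\pi]\,dx=\sum\lambda^{-l}H_l$ satisfy \eqref{lenard}.

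\subsection{Construction of the matrices}\label{suff}

\begin{proof}[Proof of Theorem \ref{roots}(1)]
Let $\mathfrak h\subset\mathfrak g$ be a Cartan subalgebra, identified with the dual of the span of $\Delta$. Let $\mathbf G$ be the simply connected group of $\mathfrak g$, and let $\varphi_i:SL_2\to\mathbf G$ correspond to the root $\alpha_i$. Define $\mathfrak h$-valued series $\mathbf J$ and $\mathbf K$ by
\[
\beta(\mathbf J)=J[\beta],\qquad\beta(\mathbf K)=K[\beta],\qquad\beta\in\Delta .
\]
This is consistent, since \eqref{JU} and \eqref{flux} are linear in $\pi$. We have $\mathbf J_t=\mathbf K_x$. Both series continue over $\mathcal X$ with monodromy $s_i$ along $\gamma_i$. As $Y$ and $Z$ are over $\R$, their coefficients grow at infinity at most like a fixed power of $\lambda$. We will remove the singularities by a gauge transformation.

First we work near $\Sigma_i$. Put $z=J[\alpha_i]$ and
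\[
g_i=\varphi_i\left(z^{-1/2}\begin{pmatrix}1&-1\\[2pt]\frac z2-\frac{z_x}{2z}&\frac z2+\frac{z_x}{2z}\end{pmatrix}\right),\qquad
n_i=\varphi_i\begin{pmatrix}0&\sqrt{-1}\\\sqrt{-1}&0\end{pmatrix}.
\]
Continuation around $\Sigma_i$ sends $g_i$ to $g_in_i$, and $n_i$ acts on $\mathfrak h$ as $s_i$. Write
\[
\mathbf J=\tfrac12z\,\alpha_i^\vee+\mathbf J^\perp,\qquad \mathbf K=\tfrac12B_iz\,\alpha_i^\vee+\mathbf K^\perp .
\]
The terms $\mathbf J^\perp,\mathbf K^\perp$ lie in the kernel of $\alpha_i$, so they commute with $\varphi_i(SL_2)$. Their components are $J[\pi]$ and $K[\pi]$ for combinations $\pi$ of $1$ and $v_i^a$, so they belong to $\Hol_i$. The matrix defining $g_i$ is the Wronskian matrix of the solutions $\psi_+,-\psi_-$ in \eqref{psi} with the exponentials removed. Therefore, with $q=-U_i/(2\kappa_i)$,
\begin{equation}\label{local}
\begin{aligned}
g_i\mathbf Jg_i^{-1}+g_{i,x}g_i^{-1}&=d\varphi_i\begin{pmatrix}0&1\\q&0\end{pmatrix}+\mathbf J^\perp,\\
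g_i\mathbf Kg_i^{-1}+g_{i,t}g_i^{-1}&=d\varphi_i\begin{pmatrix}-\frac12B_{i,x}&B_i\\qB_i-\frac12B_{i,xx}&\frac12B_{i,x}\end{pmatrix}+\mathbf K^\perp .
\end{aligned}
\end{equation}
Both right hand sides are over $\Hol_i$ by Theorem \ref{lax}.

Next we glue the leading terms $g_{i,0}$. We look for a multivalued holomorphic map $\Theta_0:\mathcal X\to\mathbf G$ with three properties: its monodromy along $\gamma_i$ is $\Theta_0\mapsto\Theta_0n_i$, each $C_i=\Theta_0g_{i,0}^{-1}$ extends holomorphically to $M\times D_i$, and it has polynomial growth at infinity. The local solutions of the first two conditions are the sections of a holomorphic principal $\mathbf G$-bundle on $M\times\C$. The monodromy at infinity normalizes a maximal torus, so it is semisimple and equals $e^{2\pi\sqrt{-1}\,\nu}$ for some $\nu\in\mathfrak g$. The section $\lambda^\nu$ extends the bundle to $M\times\mathbb P^1$.

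By Grothendieck's theorem \cite{Gro}, the restriction to a fibre $\{u_0\}\times\mathbb P^1$ reduces to a maximal torus. So it has a section over $\C$ which near infinity equals $\chi(\lambda)\lambda^\nu$ with $\chi$ meromorphic. We now extend the bundle over $M\times\{\infty\}$ using $\chi(\lambda)\lambda^\nu$ instead of $\lambda^\nu$. Then it is trivial on that fibre. The big cell of the Birkhoff factorization is open and the factors depend holomorphically on the loop \cite[Chapter 8]{PS}. Hence, after shrinking $M$, the bundle is trivial on $M\times\mathbb P^1$. A global section is the required $\Theta_0$.

The series $\Theta_0g_i^{-1}C_i^{-1}=C_i(g_{i,0}g_i^{-1})C_i^{-1}$ is a $\mathbf G$-valued series over $\M_i$ with leading term $1$. As in Lemma \ref{birk}, taking polar parts degree by degree gives $y\in\mathfrak g\otimes\R$ of positive degree such that all $e^y\Theta_0g_i^{-1}$ are over $\Hol_i$. Put $\Theta=e^y\Theta_0$ and
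\[
A=\Theta\mathbf J\Theta^{-1}+\Theta_x\Theta^{-1},\qquad B=\Theta\mathbf K\Theta^{-1}+\Theta_t\Theta^{-1}.
\]
These series are single valued. They have no poles on $\Sigma_i$, being holomorphic gauge transforms of \eqref{local}. The coefficients of $e^{\pm y}$ are bounded at infinity, so those of $A$ and $B$ grow at most like a fixed power of $\lambda$. Thus $A,B\in\mathfrak g\otimes\A[\lambda]$. Equation \eqref{zcr} is the gauge transform of $\mathbf J_t=\mathbf K_x$.

The nonzero eigenvalues of $\ad A_0$ are the elements of $\Delta$, and $\alpha_i$ is ramified along $\Sigma_i$. Finally, the component of $\mathbf J_t=\mathbf K_x$ along $\alpha_i$ is equivalent to \eqref{Ut}. So \eqref{zcr} determines the flow.
\end{proof}

\subsection{Necessity of the root system}

The idea is to linearize \eqref{zcr} at constant solutions. Corollary \ref{disp} shows that two eigenvalues of $A_0$ can interact only if their difference is $0$ or $\pm\alpha_i$, while ramification forces such interactions.

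\begin{proof}[Proof of Theorem \ref{roots}(2)]
Fix $i$. We first choose a Lenard flow such that, at some point of $\Sigma_i$,
\begin{equation}\label{nondeg}
V^i\ne V^j\quad(j\ne i),\qquad\partial_\lambda b_i\ne0 .
\end{equation}
To do so, prescribe $dh=\phi(\lambda)du^i$ at a point $u$, where $\phi$ is a polynomial vanishing at all $u^j$, $j\ne i$. By \eqref{flux}, $b_j=\phi(\lambda)(u^i-\lambda)f^i\partial_i\log p_j$ at this point. Thus $V^j=0$ for $j\ne i$, while $b_i$ is $\phi$ times a function invertible at $\lambda=u^i$. Suitable values of $\phi(u^i)$ and $\phi'(u^i)$ give \eqref{nondeg}.

The term of degree zero in \eqref{zcr} says that $[A_0,B_0]=0$. Let $\Pi_a$ be the projectors on the joint generalized eigenspaces of $A_0$ and $B_0$, with eigenvalues $\mu_a$ and $\nu_a$. Multiply the term of degree one in \eqref{zcr} by $\Pi_a$ and take the trace. The commutators drop out, and we get
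\begin{equation}\label{cons}
\partial_i\nu_a=V^i\partial_i\mu_a .
\end{equation}

We work near a generic point of $\Sigma_i$ where \eqref{nondeg} holds. After a substitution $u^i=\lambda+\tau^m$ with $m$ even, the functions $\mu_a,\nu_a$ are holomorphic in $\tau$, $\lambda$ and $u^j$, $j\ne i$. Each nonzero difference $\mu_a-\mu_b$ is a power of $\tau$ times a unit, and $\Pi_a$ has poles only on $\tau=0$. The monodromy around $\Sigma_i$ is $\sigma:\tau\mapsto e^{2\pi\sqrt{-1}/m}\tau$. Call a pair $(a,b)$ resonant if $\mu_a-\mu_b$ vanishes on $\tau=0$ and
\[
\omega(u,\mu_a-\mu_b)=\nu_a-\nu_b ,
\]
with $\omega$ as in Corollary \ref{disp}. This relation is invariant under $\sigma$, and it is symmetric because $\omega$ is odd in $k$.

\smallskip
\emph{Step 1. If $(a,b)$ is resonant, then $\mu_a-\mu_b$ equals $0$ or $\pm\alpha_i$.}

Fix $u^j$ for $j\ne i$, and consider the form $d\omega-V^idk$ in the plane $(u^i,k)$. The level curves of $\Lambda$ are $k=\pm\alpha_i(u,\lambda)$ with $\lambda$ constant. On them $\omega=\pm b_i\alpha_i$, so the form vanishes along them by Theorem \ref{lax}(1). Since $d\Lambda\neq0$ near $k=0$, we get $d\omega-V^idk=\varrho\,d\Lambda$ with $\varrho$ holomorphic. Comparing the coefficients of $dk$ gives $\varrho=\frac32(\partial_\lambda b_i)k+O(k^2)$. By \eqref{nondeg}, $\varrho$ is $k$ times a unit.

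Suppose $\mu=\mu_a-\mu_b$ is not zero. By resonance and \eqref{cons}, the form vanishes along the curve $k=\mu(u,\lambda)$ with $\lambda$ fixed. Hence $\Lambda(u,\mu)$ does not depend on $\tau$. At $\tau=0$ it equals $\Lambda(u,0)=u^i=\lambda$. Therefore $\Lambda(u,\mu)=\lambda$, which means $\mu=\pm\alpha_i$.

\smallskip
\emph{Step 2. Every index $a$ is joined to $\sigma(a)$ by a chain of resonant pairs.}

Let $\Pi$ be the sum of the $\Pi_a$ over one class of the equivalence relation generated by resonance. Let $\mathcal F$ be the ring of formal power series in $k$ and the local coordinates $\tau,\lambda,u^j$ at our point. It is a unique factorization domain. Linearizing \eqref{zcr} gives an identity of matrices over $\mathcal F$,
\[
(\omega-\ad B_0)\widehat A=(k-\ad A_0)\widehat B .
\]
Define $\Xi=(k-\ad A_0)^{-1}\widehat A$ over the field of fractions. Since $\ad A_0$ and $\ad B_0$ commute, we also have $(\omega-\ad B_0)\Xi=\widehat B$.

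On the block $\Pi_a\Xi\Pi_b$, the operators $k-\ad A_0$ and $\omega-\ad B_0$ differ by nilpotent operators from the scalars $k-\mu_a+\mu_b$ and $\omega-\nu_a+\nu_b$. So any prime other than $\tau$ in the denominator of this block divides both scalars. The first scalar is either a unit or a prime, and in the latter case it divides the second only if $(a,b)$ is resonant. The matrix $\Upsilon=[\Xi,\Pi]$ involves only non-resonant blocks. Hence its entries lie in $\mathcal F[\tau^{-1}]$. It satisfies
\begin{equation}\label{ups}
(k-\ad A_0)\Upsilon=[\widehat A,\Pi],\qquad(\omega-\ad B_0)\Upsilon=[\widehat B,\Pi].
\end{equation}
The determinant of $k-\ad A_0$ is monic in $k$, so it is not divisible by $\tau$. Therefore the order of the pole of $\Upsilon$ on $\tau=0$ is at most that of $\Pi$.

Put $k=0$ in \eqref{ups}, and compare with the derivatives of $[A_0,\Pi]=[B_0,\Pi]=0$ with respect to $u^i$. We find that $\Upsilon|_{k=0}-\partial_i\Pi$ commutes with $A_0$ and $B_0$, and hence with $\Pi$. It is also off-diagonal with respect to $\Pi$, so it is zero. Thus the pole of $\partial_i\Pi$ is not higher than that of $\Pi$. As $\partial_i=m^{-1}\tau^{1-m}\partial_\tau$ raises the order of every pole, $\Pi$ is holomorphic.

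The projectors $\Pi$ and $\sigma(\Pi)$ then coincide on $\tau=0$. They are nonzero there, because their trace is a positive integer. Projectors of different classes have zero product, so $\sigma(\Pi)=\Pi$. This proves Step 2.

\smallskip
By the two steps, the monodromy around $\Sigma_i$ changes each eigenvalue of $A_0$ by an integer multiple of $\alpha_i$. Some eigenvalue is ramified, so some resonant pair has $\mu_a-\mu_b=\alpha_i$. Thus $\alpha_i$ is an eigenvalue of the single valued operator $\ad A_0$, and so are all its continuations. Since $i$ was arbitrary, $\Delta$ is finite and every $\beta\in\Delta$ is a difference of two eigenvalues of $A_0$. Hence $s_i\beta-\beta\in\mathbb Z\alpha_i$. By \eqref{PL}, $\Delta$ is a root system.
\end{proof}

\begin{corollary}\label{ade}
The Lenard flows of the Dubrovin-Zhang hierarchy of a semisimple Dubrovin-Frobenius manifold have, locally, a polynomial Lax representation if and only if $\Delta$ is a simply laced root system. If $\det(S+S^T)\neq0$, then the whole hierarchy has one if and only if $S+S^T$ is a positive definite integer matrix.
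\end{corollary}
\begin{proof}
By Theorem \ref{lwz}, all elements of $\Delta$ have the same square length. A root system with this property is reduced and simply laced. So the first statement follows from Theorem \ref{roots}.

Let $\det(S+S^T)\ne0$. Then the Lenard flows span the hierarchy (Section \ref{DF}). For suitable paths and signs, $S+S^T$ is the Gram matrix of $\sqrt2p_1,\dots,\sqrt2p_r$ \cite[Lecture 5]{Du2}. Suppose it is integral and positive definite. Then, up to a common factor, $\Delta$ consists of vectors of square length $2$ in a positive definite integral lattice. So it is a root system. Conversely, a matrix of Cartan integers in a simply laced root system is integral and positive semidefinite.
\end{proof}

\begin{example}
Take any linearly independent $r$ roots in a root system of type $A_r$, $D_r$ or $E_r$, and let $S+S^T$ be their Gram matrix. Then the hierarchy of every manifold with Stokes matrix $S$ has a polynomial Lax representation. This includes the Stokes matrices of all simply laced quasi-Coxeter conjugacy classes, regular or not. These classes occur in Dubrovin's conjecture on algebraic manifolds (see \cite{Din1}).
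\end{example}

\begin{example}
For the logarithmic manifolds of \cite{Din2}, the intersection form is the Euclidean metric on $\C^r/S_r$, and $\Omega_\lambda$ is obtained from it by shifting one basic invariant by $-\lambda$. Hence the vanishing periods are proportional to differences of the linear coordinates on $\C^r$. So, for equal central invariants, $\Delta$ is a subsystem of $A_{r-1}$, and Theorem \ref{roots}(1) applies at semisimple points.
\end{example}

\begin{example}
For the polynomial manifold of an irreducible finite Coxeter group, the reflections $s_i$ generate that group \cite{Du2}. So its Dubrovin-Zhang hierarchy has a polynomial Lax representation only in types $A$, $D$, $E$. For a non-crystallographic group there is none for any choice of nonzero constant central invariants.

For the quantum cohomology of $\mathbb P^2$, the entries of $S$ above the diagonal can be taken to be $\pm3$, and $\det(S+S^T)=8$ \cite{Du2}. This matrix is not positive definite. Thus the hierarchy has no polynomial Lax representation, while Theorem \ref{lax} represents it by three Schr\"odinger operators.
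\end{example}

\section{Conclusion and Remarks}

We have shown that a semisimple bihamiltonian structure is glued from Adler-Gelfand-Dickey brackets of order two, and that its flows are isospectral deformations of the corresponding Schr\"odinger operators. For the Lenard flows of a Dubrovin-Zhang hierarchy, these operators combine into one polynomial matrix operator exactly when the vanishing periods form a root system.

All statements are local on $M$ and formal in the derivatives of $u$, as is the definition of the hierarchy itself. Apart from Corollary \ref{disp}, we make no claim of convergence. Theorem \ref{lax} describes the hierarchy up to a Miura transformation, and we have not given a formula for the passage to the normal coordinates of \cite{DZ}.

For the form $-\Omega_\lambda$, the definition of $\alpha_i$ reads $c_i=\frac1{48}\langle\alpha_i^\vee,\alpha_i^\vee\rangle$. This is the formula found in \cite{DLZ2} for the Drinfeld-Sokolov structures. By Theorem \ref{roots}(2), the ratios of these values are forced by the root system of the Lax operator. For unequal central invariants, we have not decided whether a non-reduced $\Delta$ gives a polynomial representation. When $S+S^T$ is degenerate, the flows outside the span of the Lenard flows are covered by Theorem \ref{lax} but not by Theorem \ref{roots}(1).

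Finally, Definition \ref{poly} concerns differential operators of finite order. Difference operators, such as that of the extended Toda hierarchy \cite{CDZ}, allow $\Delta$ to be infinite. It would be interesting to characterize the manifolds admitting them by the method of Section \ref{secroots}.

\end{document}
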